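# Sub-Gaussian diffusions exist on every doubling, linearly connected space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which complete metric spaces carry a symmetric diffusion with sub-Gaussian heat kernel estimates. For each $\beta>2$, full two-sided estimates with walk dimension $\beta$ can be realized if and only if the space is doubling and quasiconvex. For a general doubling space we identify the possible walk dimensions, up to one endpoint, by a metric critical exponent. We also show that every doubling measure on a complete linearly connected space is the symmetrizing measure of a diffusion that has sub-Gaussian estimates in a quasisymmetrically equivalent metric. No symmetry, self-similarity, finite ramification or dimension bound is assumed.

## 1. Introduction

The motivating question of Gu and Lau [GL] is which fractals carry a local regular Dirichlet form. They show that on asymmetric p.c.f. sets the obvious discrete energies can fail to produce one. We answer the existence question for forms with sub-Gaussian heat kernel estimates.

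Metric spaces have at least two points, and balls are open. A *diffusion* on $(X,m)$ means a strongly local regular symmetric Dirichlet form on $L^2(X,m)$. For $\beta>1$, it satisfies $\mathrm{HKE}(\beta)$ if it has a heat kernel with
$$
p_t(x,y)\le \frac{C}{m(B(x,t^{1/\beta}))}\exp\Big(-c\Big(\frac{d(x,y)^\beta}{t}\Big)^{\frac1{\beta-1}}\Big),\qquad t>0, \tag{1.1}
$$
and $p_t(x,y)\ge c/m(B(x,t^{1/\beta}))$ whenever $d(x,y)\le ct^{1/\beta}$. It satisfies the *full* estimate if, in addition, (1.1) can be reversed with other constants.

The *chain exponent* $\theta(X)\in[1,\infty]$ is the infimum of those $\theta$ for which there is a constant $C$ with the following property. Whenever $0<\varepsilon\le d(x,y)$, one can go from $x$ to $y$ in at most $C(d(x,y)/\varepsilon)^\theta$ steps of size less than $\varepsilon$.

The space is *quasiconvex* if any two points $x,y$ are joined by a curve of length at most $Cd(x,y)$. In that case $\theta(X)=1$. It is *linearly connected* if any $x,y$ lie in a connected set of diameter at most $Cd(x,y)$. For complete doubling spaces this is equivalent to $\theta(X)<\infty$ (see Section 2).

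**Theorem 1.** *Let $(X,d)$ be complete and doubling. For every $\beta>2\theta(X)$ there are a doubling measure $m$ and a diffusion on $(X,m)$ satisfying $\mathrm{HKE}(\beta)$ in the metric $d$. For $\beta<2\theta(X)$ there is no such pair.*

**Corollary 2.** *Let $\beta>2$. A complete metric space carries a doubling measure and a diffusion satisfying the full estimate with walk dimension $\beta$ if and only if it is doubling and quasiconvex.*

**Corollary 3.** *A complete doubling metric space carries a diffusion satisfying the scale-invariant elliptic Harnack inequality if and only if it is linearly connected.*

One may prescribe the measure instead of the metric.

**Theorem 4.** *Let $(X,d)$ be complete and linearly connected, and let $\mu$ be any doubling measure on $X$. There is a diffusion on $(X,\mu)$ that satisfies $\mathrm{HKE}(\beta')$, for some $\beta'$, in a metric quasisymmetric to $d$.*

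The existence assertions are the new content. The necessity assertions follow from [Mu20] and [KM23]. The forms we construct need not be self-similar, and we make no claim at $\beta=2\theta(X)$.

**Examples.** Let $X=\bigcup_{v\in D}(X+v)/b$ be any connected self-similar set with $D\subset\{0,\dots,b-1\}^n$. Its level-$j$ cells are lattice translates of each other, so two of them either meet or are at distance at least $cb^{-j}$. Hence $X$ is linearly connected, and Theorem 4 applies to its Hausdorff measure. This covers all asymmetric Sierpiński carpets and Menger sponges of this type. The same argument covers both examples of [GL]. The theorems also apply to boundaries of one-ended hyperbolic groups, which are doubling and linearly connected [BK].

One cannot prescribe both the metric and the measure. On an Ahlfors regular space, $\mathrm{HKE}(\beta)$ forces the domain to be the critical Besov space [GHL03]. On the eyebolted Vicsek cross that space is not dense in the continuous functions [GL, Theorem 1.2].

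### Earlier results

On a given fractal, existence was known under structural hypotheses. The main cases are:

- the gasket and nested fractals [BP, Li];
- p.c.f. sets for which a renormalization problem can be solved [Ki01, Sa, HMT];
- symmetric carpets [BB, KZ, CQ24];
- conductively homogeneous spaces [Ki23].

Self-similar constructions can fail [Pe, CQ21]. Barlow [Ba] and Murugan [Mu25] realize all admissible exponents on spaces built for the purpose. Kajino and Murugan [KM23] obtain every $\beta>2$ after changing the metric and measure, but they start from a diffusion that already satisfies the elliptic Harnack inequality. The case $X=[0,1]$ of Corollary 2 appears in [AA], where it is credited to Murugan. Our results are an analogue, for Laplacians, of the existence theorem for doubling measures [VK, LS].

### Method

We start from a very fine graph and work towards large scales. Suppose that at scale $r$ the effective conductances lie between $1$ and $K$. We multiply the energy and the measure by a weight that restores the same bounds at scale $Lr$.

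The weight makes certain connected *cells* highly conducting, and insulates them from each other except at isolated *gates*. The gates can be tuned independently, so the new conductances are comparable to $1$ with constants that do not depend on $K$. This prevents the accumulation of constants over many scales.

Scale-dependent conductances occur in [HHW, GL], and slowdown by multiscale potentials occurs in [Ow]. The colouring argument of Section 3 is in the spirit of [Ma]. Section 5 adapts the methods of De Giorgi and Moser, and Section 6 uses weak monotonicity as in [KZ, Ki23, MS].

## 2. Preliminaries

We use the following known results about a diffusion on a complete doubling space. We write $\Gamma(u;E)$ for the energy measure of $u$ evaluated on $E$.

**(F1)** Suppose $X$ is connected and $m$ is doubling. Suppose that for each ball $B=B(x,r)$ there is a continuous function $0\le\phi\le1$ in the domain, equal to $1$ near $\overline B$ and supported in $CB$, such that for all $u$ in the domain
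$$
\inf_{c\in\mathbb R}\int_B(u-c)^2dm\le Cr^\beta\,\Gamma(u;CB),\qquad
\int u^2d\Gamma(\phi)\le C\,\Gamma(u;CB)+\frac C{r^\beta}\int_{CB}u^2dm .
$$
Then $\mathrm{HKE}(\beta)$ holds. This is the characterization of [BBK, GHL15], in the form [KM23, Theorem 4.5], combined with [Mu24, Lemma 6.2]. By [EB] a capacity bound could replace the second inequality, but we prove that inequality directly.

**(F2)** If $m$ is doubling and $\mathrm{HKE}(\beta)$ holds, then so do the elliptic Harnack inequality, the Poincaré inequality and the capacity bounds [KM23, Theorem 4.5]. Consequently $\theta(X)\le\beta/2$ [Mu20, Theorem 1.6].

**(F3)** In the situation of (F2), the full estimate holds if and only if $X$ is quasiconvex. See [GT, Theorem 6.5], [Mu20, Corollary 1.8] and [KM20, Proposition A.1].

**(F4)** If the elliptic Harnack inequality holds, then a time change and a quasisymmetric change of metric give a doubling measure and $\mathrm{HKE}(\beta)$ for some $\beta$ [BM, KM23].

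From now on $X$ is complete and doubling. Fix $\alpha\ge1$ such that an $r$-separated set has at most $C(t/r)^\alpha$ points in any ball of radius $t\ge r$.

An *$r$-net* is an $r$-separated set $V$ with $X=\bigcup_{z\in V}B(z,2r)$. We make it a graph by declaring $z\sim z'$ if $0<d(z,z')\le5r$. The degrees are bounded by a constant $\Delta\geq 1$ depending only on $X$.

**Lemma 2.1.** *Let $\theta>\theta(X)$. If $V$ is an $r$-net, $z,z'\in V$, and $t\ge\max(r,d(z,z'))$, then $z$ and $z'$ are joined by a path in $V\cap B(z,Ct)$ of length at most $C(t/r)^\theta$. Here $C=C(X,\theta)$.*

*Proof.* For some $\delta<1/2$ and every $t$, any two points at distance at most $t$ are joined by at most $\delta^{-\theta}$ steps of size at most $\delta t$. Refine each step in the same way, and continue until $\delta^kt\le r$. The resulting chain has at most $\delta^{-k\theta}$ steps and stays within $2\delta^{1-\theta}t$ of $z$. Replace its interior points by nearest net points. ∎

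If we refine indefinitely, the closure of the union of the chains is compact and connected. So $\theta(X)<\infty$ implies linear connectedness. Conversely, linear connectedness gives $\theta(X)\le\alpha$, by covering a connecting set with balls of radius $\varepsilon/4$.

In Sections 3–6 we assume $\theta(X)<\infty$ and treat two cases together.

- **Case I.** A number $\beta>2\theta(X)$ is given. Fix $\theta\in(\theta(X),\beta/2)$.
- **Case II.** A doubling measure $\mu$ is given. Put $\beta=2\alpha+1$ and fix any $\theta>\theta(X)$.

We use the function $\tau(s)=\min(1,\max(0,2-3s))$. It equals $1$ for $s\le1/3$ and $0$ for $s\ge2/3$.

## 3. Cells and gates

Let $V$ be an $r$-net with graph metric $\rho$. Let $R=Lr$, let $V'\subset V$ be an $R$-net, and put
$$\ell=\lceil(\log L)^2\rceil .$$
In this section "distance", "geodesic" and "connected" refer to the graph $V$ unless $d$ is mentioned. Balls $B(\cdot,\cdot)$ are always $d$-balls.

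**Lemma 3.1.** *There is $\kappa=\kappa(X,\theta)$ with the following property. For all large $L$ there are connected sets*
$$x\in Z_x\subset S_x\subset V\cap B(x,\kappa R)\qquad(x\in V'),$$
*and a family of paths, called gates, such that:*

1. *The cells $S_x$ are at mutual distance at least $\ell$. Every vertex is within distance $\kappa\ell^\theta$ of $S=\bigcup_x S_x$.*
2. *$\#Z_x\le L^\theta\ell^\kappa$.*
3. *Each gate has length $\ell$ and joins some $Z_x$ to some $Z_y$ with $y\ne x$. It is at distance at least $20\ell$ from all other gates and from all cells other than $S_x,S_y$. Each pair of cells has at most one gate.*
4. *If $x\sim y$ in $V'$, then their cells are linked by a chain of at most $\kappa$ gates.*

*Proof.* Let $n_0$ be an integer, to be chosen depending only on $X$ and $\theta$. Put $t_0=200^{n_0}\ell$ and $s=1000t_0r$. For large $L$ we have $s\le R$, so there is an $s$-net $W$ with $V'\subset W\subset V$.

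A *$t$-skeleton* consists of connected sets $H_x\ni x$ for $x\in W$, called *hubs*, and a family of paths, called *links*, such that:

- distinct hubs are at distance at least $t$;
- each link has length $t$, joins two distinct hubs, and is at distance at least $20t$ from all other hubs and links.

Write $\mathcal N$ for the union of the hubs and links. The singletons $\{x\}$, with no links, form a $t_0$-skeleton. We describe two operations that pass from $t$ to $t'=t/200$.

*Shortening.* For each link, choose one of its ends and keep only the $t'$ steps at that end. Add the remaining subpath to the hub at the other end. A link realizes the distance between its two hubs, so the result is a $t'$-skeleton with the same $\mathcal N$.

Given $p\in\mathcal N$, we can arrange that after shortening
$$
\{z\in\mathcal N:\rho(z,p)\le t/4\}\ \text{ lies in one hub and meets no link.}\tag{3.1}
$$
This is automatic if no link is within distance $t$ of $p$. Otherwise there is exactly one such link. One of its two hubs is at distance at least $t/2$ from $p$, and we keep the end at that hub.

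*Linking.* Let $\gamma$ be a path from $x\in W$ to $y\in W$. Let $\mathcal I$ be a finite family of hubs containing every hub within distance $2t$ of $\gamma$. Let $\mathcal A\subset\mathcal I$ consist of the hubs that can be reached from $H_x$ by links between members of $\mathcal I$. Suppose $H_y\notin\mathcal A$. We construct a $t'$-skeleton in which $\mathcal A$ is strictly larger.

Let $\mathcal N_1$ be the union of the hubs in $\mathcal A$ and the links between them. Define $\mathcal N_2$ in the same way from $\mathcal I\setminus\mathcal A$. Then $\rho(\mathcal N_1,\mathcal N_2)\ge t$, and $\mathcal N_1\cup\mathcal N_2$ contains every point of $\mathcal N$ within distance $t$ of $\gamma$.

Take the last vertex of $\gamma$ within $t/4$ of $\mathcal N_1$, and the first later vertex within $t/4$ of $\mathcal N_2$. The subpath between them stays at distance at least $t/4$ from $\mathcal N$. Extend it by two geodesics of length $t/4$ to a path $\gamma'$ from some $p\in\mathcal N_1$ to some $q\in\mathcal N_2$. On these geodesics $\rho(\cdot,\mathcal N)$ equals $\rho(\cdot,p)$ and $\rho(\cdot,q)$ respectively. Hence every point of $\mathcal N$ within $t/8$ of $\gamma'$ is within $t/4$ of $p$ or of $q$.

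No link is within distance $t$ of both $p$ and $q$, because such a link would join $\mathcal A$ to $\mathcal I\setminus\mathcal A$. So we can shorten all links in such a way that (3.1) holds at both points. Now $p$ lies in a hub $H\in\mathcal A$, and $q$ lies in a hub $H'\in\mathcal I\setminus\mathcal A$.

Make the last $t'$ steps of $\gamma'$ a new link, and add the remaining subpath to $H$. The added points are at distance at least $t'$ from $H'$. All of $\gamma'$ is at distance more than $t/8\ge20t'$ from the old links and from the hubs other than $H,H'$. So we have the required $t'$-skeleton.

*Iteration.* The constants in this paragraph and the next two do not depend on $n_0$. For each edge $e=\{x,y\}$ of the net $W$, Lemma 2.1 gives a path $\gamma_e\subset V\cap B(x,Cs)$ from $x$ to $y$. By doubling, these edges can be coloured with $J\le C$ colours so that paths of the same colour are at $d$-distance at least $s$. We treat the colours in turn. In one round we apply the linking operation to all $\gamma_e$ of the current colour that still need it, and we shorten all old links. These operations can be done simultaneously, because the choices and additions for $\gamma_e$ occur within distance $3t$ of $\gamma_e$.

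The hubs remain bounded. Indeed, a point added to a hub $H$ in one round is within distance $t$ of $H$, or within distance $t$ of a path $\gamma_e$ that passes within $2t$ of $H$. The values of $t$ sum to at most $2t_0$, which corresponds to $d$-distance at most $s/100$. Let $H^0$ be the hub at the start of a colour. By induction, during that colour $H$ stays within $d$-distance $s/100$ of the union of $H^0$ and the paths of that colour passing within $d$-distance $s/2$ of $H^0$. Therefore $H_x\subset B(x,CJs)$ at all times.

For each $e$ we may thus use a fixed family $\mathcal I$, indexed by $W\cap B(x,C's)$, with at most $I\le C$ members. Then $I$ rounds suffice for each colour. Take $n_0=IJ$. We obtain an $\ell$-skeleton in which $H_x\subset B(x,Cs)$, and in which the hubs of neighbours in $W$ are joined by chains of at most $I$ links.

*Cells.* Consider the graph whose vertices are the hubs and whose edges are the links. Lemma 2.1, applied to $W$, gives for each $x\in V'$ two connected subgraphs, with all their hubs in $B(x,CR)$:

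- $T_x$ has at most $CL^\theta$ vertices, and contains $H_x$ and all $H_y$ with $y\sim x$ in $V'$;
- $T_x^*$ contains all $H_y$ with $y\in W\cap B(x,2R)$.

Colour $V'$ with boundedly many colours so that the subgraphs $T_x\cup T_x^*$ of the same colour are disjoint. For $x\in V'$, give $H_x$ the label $x$. Go through the colours. In each $T_x$, repeatedly give an unlabelled vertex the label of a labelled neighbour in $T_x$, until all of $T_x$ is labelled. Then make a second pass using the $T_x^*$. Every hub is now labelled. Each label class is connected after each pass, and spreads by at most $CR$ for each colour.

Let $Z_x$ be the union of the hubs labelled $x$ after the first pass, together with the links between them. Define $S_x$ in the same way after the second pass. For each pair $x\ne y$ such that some link joins $Z_x$ to $Z_y$, select one such link as a gate.

Property 3 and the separation in property 1 come from the skeleton. The density in property 1 follows from $W\subset S$ and Lemma 2.1. The set $Z_x$ contains at most $CL^\theta$ hubs, and a hub with its links has at most $C\ell^\alpha$ vertices. This gives property 2. Finally, a path in $T_x$ from $H_x$ to $H_y$ uses only hubs labelled in the first pass, and only boundedly many labels occur on it. This gives property 4. ∎

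## 4. Passing from one scale to the next

Fix a net $V_\circ$. Let $Y$ be its metric graph, with edges of length one, and let $\iota:Y\to V_\circ\subset X$ send each point to a nearest vertex. We pull back subsets of $X$ and weights on $X$ by $\iota$, without changing notation. Functions on $Y$ are continuous and belong to $H^1$ on each edge.

An *energy* is an expression $\Gamma(u)=a|u'|^2dy$, where $a$ is a positive continuous function on $X$. We write $\Gamma(u;E)$ for its integral over $\iota^{-1}E$.

Let $m$ be a measure on $X$, and let $A\geq 12$ and $K\geq1$ be constants. For an $r$-net $V\subset V_\circ$ and $z\in V$, put $B_z=B(z,Ar)$. We call $(\Gamma,m)$ *tame on $V$* if the following hold for every $z\in V$.

- **(T1)** $|u(z)-u(z')|^2\le\Gamma(u;B_z)$ for all $z'\sim z$ and all $u$.
- **(T2)** There is a function $0\le\phi_z\le1$, equal to $1$ on $B(z,2r)$ and to $0$ off $B_z$, such that for all $u$
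$$\int u^2d\Gamma(\phi_z)\le K\big(u(z)^2+\Gamma(u;B_z)\big).$$
- **(T3)** $1\le m(B(z,2r))\le K$.

**Proposition 4.1.** *For every sufficiently large $A$ there are $K$, $L\ge20A$ and $\Lambda$, independent of the nets, such that:*

*(a) The energy $|u'|^2dy$ with the counting measure of $V_\circ$ is tame on $V_\circ$.*

*(b) Let $(\Gamma,m)$ be tame on an $r$-net $V$, and let $V'\subset V$ be an $R$-net, $R=Lr$. Then there is $w:X\to[\Lambda^{-1},\Lambda]$ such that $(w\Gamma,L^{-\beta}wm)$ is tame on $V'$. Moreover $\log w$ is $(\Lambda/r)$-Lipschitz, and $w\ge2$ on $V'$. In Case II we also have*
$$w(x)\ge2\mu(B(x,r))/\mu(B(x,R))\qquad(x\in X).$$

*Proof.* For (a), let $r$ be the scale of $V_\circ$. Take $\phi_z$ linear on edges, equal to $1$ at the vertices in $B(z,7r)$ and to $0$ at the other vertices. Lemma 2.1 gives (T2) once $A$ and $K$ are large. Conditions (T1) and (T3) are clear.

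For (b) the order of the constants matters.

- The letters $\kappa,\kappa_1,\dots$ denote constants depending only on $X$ and $\theta$.
- The letter $C$ may also depend on $A,\beta,\mu$, but **never on $K$ or $L$**.
- We fix $A$ and $K$, and take $L$ sufficiently large in terms of them.

We shall obtain tameness on $V'$ with constants $\kappa$ and $C$ in place of $A$ and $K$. Choosing $A\ge\kappa$, then $K\ge C$, and then $L$ proves the proposition. For large $L$, the lengths $Ar$, $\ell^Cr$ and $\sqrt L\,r$ are much smaller than $R$, so they do not affect the constants $\kappa$.

### Step 0. The weight and three inequalities

Apply Lemma 3.1. In Case I put $M=L^\theta\ell^\kappa$. In Case II replace each $Z_x$ by $S_x$ and put $M=L^\alpha\ell$. In both cases
$$\#Z_x\le M,\qquad M\ge L,\qquad M^2=o(L^\beta).$$
Put $\lambda=1/(4\Delta)$. Then $\sum_z\lambda^{\rho(z,p)}\le2$ for every vertex $p$, and $\lambda^{\ell/4}$ decays faster than any power of $L$.

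Let $(\chi_z)_{z\in V}$ be a $(C/r)$-Lipschitz partition of unity on $X$, with $\chi_z=0$ off $B(z,3r)$ and $\chi_z\ge1/C$ on $B(z,2r)$. By (T3), the numbers $q_z=\int\chi_z\,dm$ lie in $[1/C,CK]$.

Orient each gate as $g=(g_0,\dots,g_\ell)$. We shall choose integers $0\le k_g\le\ell-1$. Let $Z_x^+$ consist of $Z_x$ and the points $g_1,\dots,g_{k_g}$ of all gates starting in $Z_x$. Put $Z=\bigcup Z_x$ and $Z^+=\bigcup Z_x^+$. Define heights
$$
t_p=M\quad(p\in Z^+\setminus V'),\qquad t_x=L^\beta\Big/\sum_zq_z\lambda^{\rho(z,x)}\quad(x\in V').
$$
For large $L$ all heights lie in $[M,CL^\beta]$. For $z\in V$ set
$$
\sigma(z)=\max_{p\in Z^+}t_p\lambda^{\rho(z,p)},\qquad
b(z)=\begin{cases}L^{-\alpha}\lambda^{\rho(z,S)}&\text{in Case I},\\ \mu(B(z,r))/\mu(B(z,R))&\text{in Case II}.\end{cases}
$$
Finally put
$$\omega=\sigma+b,\qquad w=\sum_z\omega(z)\chi_z,\qquad\widetilde\Gamma=w\Gamma .$$
The values of $\omega$ at neighbours have ratio at most $C$. Hence $C^{-1}\omega(z)\le w\le C\omega(z)$ on $B_z$. Also $e^{-C\ell^\theta}\le b\le1$.

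Let $\pi z$ be a maximizing point in the definition of $\sigma(z)$. Call $z$ *remote* if $\rho(z,\pi z)>\ell/4$. In any ball of radius $\kappa R$,
$$
\sum_zb(z)+\sum_{z\text{ remote}}\sigma(z)\le C. \tag{4.1}
$$

*Connected sets.* If $E\subset V$ is finite and connected, then (T1) and Cauchy–Schwarz give
$$
(\operatorname{osc}_Eu)^2\le \frac{C\,\#E}{\min_E\omega}\ \widetilde\Gamma\Big(u;\bigcup_{z\in E}B_z\Big). \tag{4.2}
$$

*Interpolation.* For $f:V\to\mathbb R$ put
$$Pf=\frac{\sum_zf(z)\phi_z}{\sum_z\phi_z},\qquad Df(z)=\max_{d(z,z')<2Ar}|f(z')-f(z)| .$$
At each point, $Pf$ is a convex combination of values of $f$ within $d$-distance $Ar$. We have $\sum_z\phi_z\ge1$ and $(Pf)'=\sum_z(f(z)-Pf)\phi_z'/\sum_z\phi_z$. So (T2) gives, for every set $U$ and every $v$,
$$
\int_Uv^2d\widetilde\Gamma(Pf)\le CK\sum_{z:\,B_z\cap U\ne\emptyset}Df(z)^2\Big(\omega(z)v(z)^2+\widetilde\Gamma(v;B_z)\Big). \tag{4.3}
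$$

*A Hardy inequality.* Let $E\subset V$. For each $z\in E$ choose a geodesic $z=y_0,y_1,\dots$ to $\pi z$, and let $\widehat E$ be the union of the balls $B_y$ over all vertices $y$ of these geodesics. Then
$$
\sum_{z\in E}\sigma(z)|u(z)-u(\pi z)|^2\le C\,\widetilde\Gamma(u;\widehat E). \tag{4.4}
$$
Indeed, $\sigma(z)\le\lambda^i\omega(y_i)$, and $|u(z)-u(\pi z)|^2\le\sum_i2^{i+1}\Gamma(u;B_{y_i})$. A given vertex occurs as $y_i$ for at most $\Delta^i$ points $z$. Since $2\lambda\Delta=1/2$, summation gives (4.4). In Case I the same proof applies with $b$ in place of $\sigma$, and a nearest point of $S$ in place of $\pi z$.

### Step 1. Tuning the gates

For $x\in V'$ put $f_x=\tau(\rho(\cdot,Z_x)/\ell)$ and $F_x=Pf_x$. At vertices within distance $\ell/4$ of $Z_x$ we have $F_x=1$. At vertices at distance at least $3\ell/4$ from $Z_x$ we have $F_x=0$. Moreover $Df_x\le C/\ell$, and
$$
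Df_x(z)\ne0\quad\Longrightarrow\quad\rho(z,Z_x)<3\ell/4\ \text{ and }\ \rho(z,Z)>\ell/4. \tag{4.5}
$$

Let $g$ be a gate from $Z_x$ to $Z_y$, and put $U_g=\bigcup\{B_z:\rho(z,g_0)\le7\ell\}$. These sets are pairwise disjoint. If $\rho(z,g_0)\le8\ell$, then $\sigma(z)\ge M\lambda^{8\ell}$, whereas the interior points of other gates contribute at most $M\lambda^{12\ell}$. Hence $w$ on $U_g$ depends only on the parameter $k=k_g$. Define
$$
c_g(k)=\inf\{\widetilde\Gamma(u;U_g):u=1\text{ on }Z_x,\ u=0\text{ on }Z_y\}.
$$

If $k=0$, then the vertices in (4.5) with $\rho(z,g_0)\le 8\ell$ are remote. Testing with $F_x$ and using (4.3) and (4.1) gives $c_g(0)\le CK\ell^{-2}<1$. If $k=\ell-1$, then $\omega\ge M$ on the whole gate, and (4.2) gives $c_g(\ell-1)\ge M/(C\ell)>1$.

Increasing $k$ by one multiplies $w$ by a factor between $1$ and $1/\lambda$ at each point. We can therefore fix all the $k_g$ so that
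$$
1\le c_g(k_g)<1/\lambda. \tag{4.6}
$$
These bounds do not involve $K$.

### Step 2. Resistance

By (4.2), $(\operatorname{osc}_{Z_x^+}u)^2\le C\widetilde\Gamma(u;B(x,\kappa R))$. Suppose a gate $g$ joins $Z_x$ and $Z_y$, and that $\delta=\min_{Z_x}u-\max_{Z_y}u$ is positive. Truncating and rescaling $u$, we get $\delta^2\le\widetilde\Gamma(u;U_g)$ from (4.6). The same applies to $-u$.

Combine these estimates with property 4 of Lemma 3.1, and with Lemma 2.1 for $V'$. For every $\kappa$ we obtain $\kappa'$ such that
$$
|u(z)-u(x)|^2\le C\,\widetilde\Gamma(u;B(x,\kappa'R))\qquad\big(x\in V',\ z\in Z^+\cap B(x,\kappa R)\big). \tag{4.7}
$$

### Step 3. Capacity

*For each $x\in V'$ there is $\psi_x\ge0$, vanishing off $B(x,\kappa R)$, with $\psi_x\ge1/2$ on $Z_x^+$ and $\widetilde\Gamma(\psi_x;X)\le C$.*

In this step $g$ ranges over the boundedly many gates with an end in $Z_x$. By (4.6), choose $0\le h_g\le1$ with $\widetilde\Gamma(h_g;U_g)\le1/\lambda$, equal to $1$ on $Z_x$ and to $0$ on the set $Z_y$ at the other end of $g$. Put
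$$
e_g=\tau\big(\rho(\cdot,g_0)/(9\ell)\big),\qquad\eta_g=Pe_g,\qquad\psi_x=F_x+\sum_g\eta_g(h_g-F_x).
$$
Each $\eta_g$ vanishes off $U_g$. So $\psi_x$ is nonnegative, has the required support, and equals $1$ on $Z_x$.

Let $O$ be the union of the $B_z$ for which $\rho(z,g_0)\ge5\ell/2$ for all $g$. Off $O$ we have $\sum_g\eta_g=1$. Therefore
$$
\tfrac13\widetilde\Gamma(\psi_x;X)\le\widetilde\Gamma(F_x;O)+\sum_g\widetilde\Gamma(h_g;U_g)+\sum_g\int(h_g-F_x)^2d\widetilde\Gamma(\eta_g).
$$
By (4.5) and the isolation of the gates, every vertex that contributes to (4.3) for the first term is remote. That term is thus at most $CK\ell^{-2}\le1$. The second term is at most $C$.

For the third term, fix $g$ and put $v=h_g-F_x$ and $E=\{De_g\ne0\}$. Then $De_g\le C/\ell$, and $5\ell/2\le\rho(z,g_0)\le13\ell/2$ on $E$. For $z\in E$ we have $B_z\subset O\cap U_g$, so $\sum_E\widetilde\Gamma(v;B_z)\le C$.

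If $z\in E$ is not remote, then $\pi z\in Z_x\cup Z_y$ and $F_x(z)=h_g(\pi z)$. Thus $v(z)=h_g(z)-h_g(\pi z)$. Apply (4.4) to $h_g$ and these vertices; the corresponding balls lie in $U_g$. For the remaining contributions use $|v|\le1$ and (4.1). This gives $\sum_E\omega v^2\le C$. By (4.3), the third term is at most $CK\ell^{-2}\le1$.

Hence $\widetilde\Gamma(\psi_x;X)\le C$. By (4.2), the oscillation of $\psi_x$ on $\{g_0,\dots,g_{k_g}\}$ is at most $C(\ell/M)^{1/2}\le1/2$. So $\psi_x\ge1/2$ on $Z_x^+$.

### Step 4. A preliminary cutoff

*There is $\kappa_1$ with the following property. For $x\in V'$ and $B^*=B(x,\kappa_1R)$, there is $0\le\eta\le1$, equal to $1$ on $B(x,2R)$ and to $0$ off $B^*$, such that*
$$
\int v^2d\widetilde\Gamma(\eta)\le\widetilde\Gamma(v;B^*)\qquad\text{whenever }v=0\text{ on }Z^+\cap B^*. \tag{4.8}
$$

We take $\eta=Pf$, where $f=1$ on $B(x,3R)$ and $f=0$ off $B(x,\kappa R)$. The function $f$ is specified below. Put $E=\{Df\ne0\}$, and choose $\kappa_1$ so that $B^*$ contains all the cells, paths and balls used in this step.

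For the $z\in E$ with $\rho(z,\pi z)\le\sqrt L$ we have $v(\pi z)=0$, and (4.4) applies. For the others, $\sigma(z)\le CL^\beta\lambda^{\sqrt L}\le b(z)$. So (4.3) gives
$$
\int v^2d\widetilde\Gamma(\eta)\le CK\|Df\|_\infty^2\Big(\widetilde\Gamma(v;B^*)+\sum_{z\in E}b(z)v(z)^2\Big). \tag{4.9}
$$

*Case I.* Let $S^1$ be the union of the cells meeting $B(x,4R)$, and let $S^0=S\setminus S^1$. Put
$$f=\tau\Big(\frac12+\frac{\rho(\cdot,S^1)-\rho(\cdot,S^0)}{2\ell}\Big),$$
with $f\equiv1$ if $S^0$ is empty. By the density of $S$, this function has the required values near $x$ and far from $x$. We have $Df\le C/\ell$. Since $\rho(S^0,S^1)\ge\ell$, we have $\rho(\cdot,S)>\ell/4$ on $E$. Hence $\sum_Eb\le C\lambda^{\ell/4}$.

For $z\in E$ let $\bar z\in S_y$ be a nearest point of $S$. We have $v(y)=0$, $\#S_y\le CL^\alpha$, and $\omega\ge L^{-\alpha}$ on $S_y$. So (4.2) gives $v(\bar z)^2\le CL^{2\alpha}\widetilde\Gamma(v;B^*)$. Together with the Hardy inequality for $b$, this yields
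$$\sum_Ebv^2\le C\big(1+L^{2\alpha}\lambda^{\ell/4}\big)\widetilde\Gamma(v;B^*).$$
The right side of (4.9) is therefore at most $CK\ell^{-2}\widetilde\Gamma(v;B^*)$.

*Case II.* Put $f=\tau(d(\cdot,x)/(9R))$, so that $Df\le C/L$. Each $z\in E$ is joined to $S=Z$ by a path of length at most $\kappa\ell^\theta$. By doubling, $b\ge\ell^{-C}b(z)$ on this path. So (4.2) gives
$$b(z)v(z)^2\le\ell^C\,\widetilde\Gamma(v;B(z,C\ell^\theta r)).$$
These balls have overlap at most $\ell^C$. The right side of (4.9) is therefore at most $CK\ell^CL^{-2}\widetilde\Gamma(v;B^*)$.

In both cases (4.8) follows for large $L$.

### Step 5. The cutoff at scale $R$

Let $T=Z^+\cap B^*$. Adding boundedly many of the functions $2\psi_y$ gives a function of energy at most $C$ that is at least $1$ on $T$ and vanishes off a ball $B^{**}=B(x,\kappa_2R)\supset B^*$.

Let $h$ minimize $\widetilde\Gamma(\cdot\,;X)$ under these two constraints. By truncation we may take $0\le h\le1$, so $h=1$ on $T$. Minimality gives numbers $\xi_z\ge0$ such that
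$$\int d\widetilde\Gamma(h,\zeta)=\sum_{z\in T}\xi_z\zeta(z)\qquad\text{for all $\zeta$ vanishing off $B^{**}$.}$$
Taking $\zeta=h$ shows that $\sum\xi_z\le C$. Taking $\zeta=u^2h$, and using Cauchy–Schwarz and (4.7), gives
$$
\int u^2d\widetilde\Gamma(h)\le2\sum_{z\in T}\xi_zu(z)^2+4\widetilde\Gamma(u;B^{**})\le C\big(u(x)^2+\widetilde\Gamma(u;B(x,\kappa_3R))\big).
$$

Put $\phi=h+\eta(1-h)$. It takes values in $[0,1]$, equals $1$ on $B(x,2R)$, and vanishes off $B^{**}$. Its derivative is $(1-\eta)h'+(1-h)\eta'$. Applying (4.8) to $v=u(1-h)$, we obtain
$$
\int u^2d\widetilde\Gamma(\phi)\le6\int u^2d\widetilde\Gamma(h)+4\widetilde\Gamma(u;B^*)\le C\big(u(x)^2+\widetilde\Gamma(u;B(x,\kappa_3R))\big). \tag{4.10}
$$

### Step 6. Mass, and conclusion

By the choice of $t_x$,
$$\int_{B(x,2R)}w\,dm\ge t_x\sum_{\rho(z,x)\le\ell}q_z\lambda^{\rho(z,x)}\ge L^\beta/2 .$$
The set $Z^+\cap B(x,4R)$ has at most $CM$ points, of which at most $C$ belong to $V'$. Using (4.1), we get
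$$
\int_{B(x,2R)}w\,dm\le CK+\sum_{p\in Z^+\cap B(x,4R)}t_p\sum_zq_z\lambda^{\rho(z,p)}\le CK+CKM^2+CL^\beta\le CL^\beta .
$$

Now multiply $w$ by a sufficiently large constant $C$. Then (4.7) gives (T1), (4.10) gives (T2), and the last two displays give (T3), with constants $\kappa$ and $C$ as promised. The required lower bounds on $w$ follow from $t_x\ge M$ and $\omega\ge b$. Since $e^{-C\ell^\theta}\le\omega\le CL^\beta$, a suitable $\Lambda$ exists once $L$ is fixed. ∎

## 5. All scales, and continuous cutoffs

Fix $A$ so large that, for every net of scale at most $t$, the paths of Lemma 2.1 between points of a ball $B(y,4t)$ lie in $B(y,At)$. Fix $K,L,\Lambda$ as in Proposition 4.1. From now on constants may depend on all four.

Put $r_n=L^{-n}$, and choose $r_n$-nets $V_n\subset V_{n+1}$ for $n\in\mathbb Z$. For $n\ge0$ use increasing maximal separated subsets of $X$. For $n<0$ take a maximal $r_n$-separated subset of $V_{n+1}$. Let $p_n:X\to V_n$ be a Borel nearest-point map, and fix $o\in X$.

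Fix $N\ge0$ and take $V_\circ=V_N$. Apply Proposition 4.1 repeatedly. For each $n<N$ it gives a weight $w_n$ for the passage from $V_{n+1}$ to $V_n$. Define $a_n$, for $n\le N$, by
$$a_0(x)=\prod_{k<0}\frac{w_k(x)}{w_k(o)},\qquad a_{n+1}=w_na_n .$$
The Lipschitz bounds show that the product converges, and that
$$
|\log a_n(x)-\log a_n(y)|\le\frac{2\Lambda\,d(x,y)}{r_n},\qquad\Lambda^{-1}\le \frac{a_{n+1}}{a_n}\le\Lambda,\qquad a_{n+1}\ge2a_n\text{ on }V_n. \tag{5.1}
$$

Put $\Gamma_N(u)=a_N|u'|^2dy$ and $m_N=r_N^\beta\sum_{z\in V_N}a_N(z)\delta_z$. By construction, $(a_n^{-1}\Gamma_N,\ r_n^{-\beta}a_n^{-1}m_N)$ is tame on $V_n$ for every $n\le N$. Write $P_n,D_n$ for the corresponding operators. Tameness, (5.1) and the proof of (4.3) give, uniformly in $N$,
$$
a_n(x)|u(x)-u(y)|^2\le C\,\Gamma_N(u;B(x,Ar_n))\qquad(x\sim y\text{ in }V_n), \tag{5.2}
$$
$$
\int_Uv^2d\Gamma_N(P_nf)\le C\sum_{z\in V_n:\ d(z,U)<Ar_n}D_nf(z)^2\Big(a_n(z)v(z)^2+\Gamma_N(v;B(z,Ar_n))\Big), \tag{5.3}
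$$
$$
m_N(B(x,2r_n))\asymp r_n^\beta a_n(x)\qquad(x\in V_n). \tag{5.4}
$$

For $k<N$ and $u$ defined on $V_k$, put
$$
\mathsf E_k^N(u)=\sum_{z\in V_k}a_k(z)\sum_{z'\sim z}(u(z)-u(z'))^2\,\delta_z,\qquad Q_ku=P_{k+1}(u\circ p_k).
$$
Since $L\ge20A$, we have $Q_ku=u$ on $V_k$. Also, points at $d$-distance less than $2Ar_{k+1}$ have equal or adjacent images under $p_k$. Hence (5.3) gives
$$
\Gamma_N(Q_ku;B(x,t))\le C\,\mathsf E_k^N(u;B(x,t+3r_k)). \tag{5.5}
$$

The cutoffs from (T2) need not be equicontinuous as $N\to\infty$, so we now construct better ones. Call $h$ *harmonic off $V_k$* if $\int d\Gamma_N(h,\zeta)=0$ for all compactly supported $\zeta$ that vanish on $V_k$. Such a function is monotone on each edge of $Y$.

**Lemma 5.1.** *There is $c\in(0,1)$ with the following property. Let $k\le n\le N$, $x\in V_n$ and $B=B(x,5Ar_n)$. Suppose $h$ is harmonic off $V_k$, $h\ge0$ on $B$, and $h\ge1$ on $\{x\}\cup(V_k\cap B)$. Then $h\ge c$ on $V_N\cap B(x,3r_n)$.*

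*Proof.* Adding $\varepsilon>0$ and letting it tend to zero at the end, we may assume $h\ge\varepsilon$ on $B$. Put $v=(-\log h)_+$ on $B$. Let $\eta$ vanish off $B$, and let $t\ge0$. The functions $\eta^2(1/h-1)_+$ and $\eta^2(v-t)_+/h$ vanish on $V_k$. Testing with them and using Cauchy–Schwarz gives
$$
\int\eta^2d\Gamma_N(v)\le4\Gamma_N(\eta;X),\qquad\int\eta^2d\Gamma_N((v-t)_+)\le4\int(v-t)_+^2d\Gamma_N(\eta). \tag{5.6}
$$

Fix $y\in V_N\cap B(x,3r_n)$ and put $\Omega_j=B(y,2Ar_j)$. The first inequality, with $\eta=P_n\mathbf 1_{B(y,3Ar_n)}$, gives $\Gamma_N(v;\Omega_n)\le C_0a_n(y)$.

Let $J\geq 1$ be an integer to be chosen. We construct levels $0=t_n<t_{n+1}<\cdots$ such that $v_j=(v-t_j)_+$ vanishes at some point of $V_j\cap B(y,4r_j)$ and
$$\Gamma_N(v_j;\Omega_j)\le C_04^{n-j}a_j(y).$$
This holds for $j=n$. Given $t_j$, let $i=\min(j+J,N)$. By (5.2) at level $i$ and Lemma 2.1, we have $v_j\le C_J2^{n-j}$ on $V_i\cap B(y,4r_j)$. Put $t_{j+1}=t_j+C_J2^{n-j}$, so that $v_{j+1}$ vanishes on that set. If $i=N$, stop.

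Otherwise let $f=\tau(d(\cdot,y)/(5r_j))$ and $\eta=P_if$. Then $\eta=1$ on $\Omega_{j+1}$. Also $D_if\le CL^{-J}$, and $D_if$ vanishes off $B(y,4r_j)$. So (5.6) and (5.3) give
$$\Gamma_N(v_{j+1};\Omega_{j+1})\le CL^{-2J}\,\Gamma_N(v_j;\Omega_j),$$
where $C$ does not depend on $J$. Choose $J$ with $CL^{-2J}\le1/(4\Lambda)$. Then the induction continues.

When the process stops, $v(y)\le t_{j+1}\le2C_J$. ∎

**Lemma 5.2.** *There is $\gamma\in(0,1]$ such that every function $0\le h\le1$ that is harmonic off $V_k$, $k\le N$, satisfies*
$$|h(y)-h(y')|\le C(d(y,y')/r_k)^\gamma\qquad(y,y'\in V_N).$$

*Proof.* Let $O_n$ be the oscillation of $h$ on $V_N\cap B(y,r_n)$, and let $x_n=p_n(y)$. Call $n\in(k,N]$ *good* if $B(x_n,5Ar_n)$ contains no point of $V_k\setminus\{x_n\}$.

For good $n$, consider $h-\inf h$ and $\sup h-h$, with the extrema taken over $V_N\cap B(y,r_{n-1})$. One of these functions is at least $O_{n-1}/2$ at $x_n$. Lemma 5.1 then gives $O_n\le(1-c/2)O_{n-1}$.

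If $n$ is not good, some $p\in V_k$ satisfies $r_n/2\le d(y,p)<6Ar_n<r_k/2$. There is at most one point of $V_k$ this close to $y$, and the intervals $[r_n/2,6Ar_n)$ are disjoint. So at most one $n$ is not good, and the estimate follows. ∎

**Lemma 5.3.** *Let $x\in V_n$. For all large $N$ there is $0\le\phi_N\le1$ on $Y$, equal to $1$ on $V_N\cap B(x,4r_n)$ and to $0$ on $V_N\setminus B(x,8r_n)$. It is Hölder continuous on $V_N$, uniformly in $N$, and for all $u$*
$$
\int u^2d\Gamma_N(\phi_N)\le C\big(a_n(x)u(x)^2+\Gamma_N(u;B(x,Cr_n))\big). \tag{5.7}
$$

*Proof.* Put $f=\tau(d(\cdot,x)/(12r_n))$. Take the least $k>n$ such that $\varepsilon=6Ar_k/r_n\le c/8$. Thus $k-n$ is a constant. For $N>k$, let $h$ minimize $\Gamma_N(\cdot\,;X)$ among the functions equal to $f$ on $V_k$. We may take $0\le h\le1$. This function is harmonic off $V_k$, and comparison with $Q_kf$ gives $\Gamma_N(h;X)\le Ca_n(x)$.

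Let $\delta=\sup_{V_N}(f-h)\ge0$. For $z\in V_k$, the function $h-f(z)+\delta+\varepsilon$ is nonnegative on $B(z,5Ar_k)$, and is at least $\delta$ at the points of $V_k$ in that ball. By Lemma 5.1 it is at least $c\delta$ on $V_N\cap B(z,3r_k)$. Therefore $\delta\le(1-c)\delta+2\varepsilon$, so $\delta\le1/4$. The same argument applies to $-h$ and $-f$. Hence $|h-f|\le1/4$ on $V_N$.

Put $\phi_N=1-\tau(h)$. It has the stated values, and Lemma 5.2 gives its continuity.

For compactly supported $\zeta$, harmonicity gives
$$\int d\Gamma_N(h,\zeta)=\sum_{z\in V_k}\xi_z\zeta(z),\qquad \xi_z=\int d\Gamma_N(h,Q_k\mathbf 1_{\{z\}}).$$
By Cauchy–Schwarz, $|\xi_z|\le Ca_n(x)$ for $z\in B(x,9r_n)$. Take $\zeta=u^2(h-1/3)_+$, which vanishes off that ball. We get
$$
\int_{\{h>1/3\}}u^2d\Gamma_N(h)\le Ca_n(x)\sum_{z\in V_k\cap B(x,9r_n)}u(z)^2+4\Gamma_N(u;B(x,9r_n)).
$$
The sum has boundedly many terms, so (5.2) at level $k$ and Lemma 2.1 give (5.7). ∎

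## 6. The limiting form

Choose a subsequence $N\to\infty$ along which the following hold:

- each $a_n$ converges locally uniformly;
- $m_N$ converges vaguely to a measure $m$;
- for each of the countably many pairs $(n,x)$ with $x\in V_n$, Hölder extensions of $\phi_N|_{V_N}$ to $X$ converge locally uniformly to a function $\phi_{n,x}$.

This is possible by (5.1), (5.4) and Lemma 5.3. We keep the notation $a_n$ for the limits, and write $\mathsf E_k$ for the limit of $\mathsf E_k^N$. The function $\phi_{n,x}$ is continuous, equals $1$ on $B(x,4r_n)$, and vanishes off $B(x,9r_n)$.

The bounds (5.1) persist. Applying (5.4) to a bounded cover and to a smaller interior ball gives
$$m(B(x,r_n))\asymp r_n^\beta a_n(x)\qquad(x\in X).$$
In particular $m$ is doubling.

Let $\nu=m$ in Case I and $\nu=\mu$ in Case II. Put
$$\Psi_n(x)=\nu(B(x,r_n))/a_n(x).$$
In Case I we have $\Psi_n\asymp r_n^\beta$. In Case II, Proposition 4.1 gives $\Psi_{n+1}\le\Psi_n/2$. In both cases
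$$
\Psi_k\le C2^{n-k}\Psi_n\ \ (k\ge n),\qquad\Psi_n\le C\Psi_{n+1},\qquad\Psi_n(x)\asymp\Psi_n(y)\ \text{ if }d(x,y)\le3r_n. \tag{6.1}
$$

**Definition of the form.** Let
$$\mathcal C=\Big\{u\in C_c(X):\sup_{k\ge0}\mathsf E_k(u;X)<\infty\Big\}.$$
Fix a nonprincipal ultrafilter on $\mathbb N$. For $u\in\mathcal C$, let $\Gamma(u)$ be the weak limit of the measures $\mathsf E_k(u)$ along it. These measures are supported in a fixed compact set. Put $\mathcal E(u)=\Gamma(u;X)$. Then $\mathcal C$ is an algebra, and $\mathcal E$ is a nonnegative quadratic form on which normal contractions operate.

**Weak monotonicity.** Let $u\in\mathcal C$ and $k>n$. Apply (5.2) to $Q_ku$ and use (5.5). Let $N\to\infty$, and then take the limit in $k$. This gives
$$
a_n(x)|u(x)-u(y)|^2\le C\,\Gamma(u;B(x,Cr_n))\qquad(x\sim y\text{ in }V_n). \tag{6.2}
$$
Summing, we get $\sup_n\mathsf E_n(u;X)\le C\mathcal E(u)$.

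**Cutoffs.** Let $\phi=\phi_{n,x}$, $u\in C_c(X)$ and $k>n$. By uniform continuity there are $\varepsilon_k\to0$, independent of $N$, such that $u(z)^2\le2(Q_ku)^2+\varepsilon_k$ on $B(z,Ar_k)$ for each $z\in V_k$. By (5.2), (5.7) and (5.5),
$$
\begin{aligned}
\int u^2d\mathsf E_k^N(\phi_N)&\le C\int\big((Q_ku)^2+\varepsilon_k\big)\,d\Gamma_N(\phi_N)\\
&\le Ca_n(x)\big(u(x)^2+\varepsilon_k\big)+C\,\mathsf E_k^N(u;B(x,Cr_n)).
\end{aligned}
$$
Let $N\to\infty$. Taking $u=1$ on a sufficiently large ball shows that $\phi\in\mathcal C$. For $u\in\mathcal C$, the limit in $k$ gives
$$
\int u^2d\Gamma(\phi_{n,x})\le Ca_n(x)u(x)^2+C\,\Gamma(u;B(x,Cr_n)). \tag{6.3}
$$
By the Stone–Weierstrass theorem, $\mathcal C$ is uniformly dense in $C_c(X)$. Finite maxima of the $\phi_{n,x}$ provide a cutoff in $\mathcal C$ for any compact set inside any open set. In particular $\mathcal C$ is dense in $L^2(\nu)$.

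**Poincaré inequality.** For $y\in X$, the points $p_k(y)$ and $p_{k+1}(y)$ are joined by a path of bounded length in $V_{k+1}$. So (6.2) gives, for $u\in\mathcal C$,
$$|u(p_{k+1}y)-u(p_ky)|^2\le C\,\Psi_k(y)\,\frac{\Gamma(u;B(y,Cr_k))}{\nu(B(y,r_k))}.$$
Let $x\in V_n$, $B=B(x,3r_n)$ and $k\ge n$. Fubini's theorem, doubling and (6.1) give
$$\|u\circ p_{k+1}-u\circ p_k\|_{L^2(B,\nu)}^2\le C2^{n-k}\Psi_n(x)\,\Gamma(u;B(x,Cr_n)).$$
By (6.2), the same bound with $k=n$ holds for $u\circ p_n-u(x)$. Since $u\circ p_k\to u$ uniformly, summing the norms yields
$$
\int_B|u-u(x)|^2d\nu\le C\Psi_n(x)\,\Gamma(u;B(x,Cr_n)). \tag{6.4}
$$
Consequently
$$
a_n(x)u(x)^2\le C\,\Gamma(u;B(x,Cr_n))+\frac C{\Psi_n(x)}\int_Bu^2d\nu. \tag{6.5}
$$

**Closability.** Let $(u_j)\subset\mathcal C$ be $\mathcal E$-Cauchy, with $u_j\to0$ in $L^2(\nu)$. For $x\in V_n$, (6.5) gives
$$\limsup_ju_j(x)^2\le C\sup_j\mathcal E(u_j)/a_n(x).$$
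The nets are nested, so $a_n(x)\to\infty$ by (5.1). Hence $u_j\to0$ pointwise on $\bigcup_nV_n$. By Fatou's lemma and weak monotonicity, for every $n$,
$$\mathsf E_n(u_j;X)\le\liminf_i\mathsf E_n(u_j-u_i;X)\le C\liminf_i\mathcal E(u_j-u_i).$$
Thus $\mathcal E(u_j)\to0$, and the form is closable.

**The diffusion.** The closure $(\mathcal E,\mathcal F)$ is a regular Dirichlet form on $L^2(\nu)$. Suppose $u,v\in\mathcal C$ and $u$ is constant near the support of $v$. Then their discrete mutual energies vanish for all large $k$, so $\mathcal E(u,v)=0$. As $\mathcal C$ is an algebra containing cutoffs, strong locality passes to the closure [FOT, Theorems 3.1.1, 3.1.2 and Exercise 3.1.1].

For $u,g\in\mathcal C$, the quantity $\mathcal E(u,ug)-\frac12\mathcal E(u^2,g)$ is the limit along the ultrafilter of
$$\sum_{z\in V_k}\sum_{z'\sim z}a_k(z)\,\frac{g(z)+g(z')}2\,(u(z)-u(z'))^2 .$$
This limit is $\int g\,d\Gamma(u)$. So $\Gamma(u)$ is the energy measure of $u$.

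Put $\Psi(x,r)=\Psi_n(x)$ for $r_{n+1}<r\le r_n$. The ball $B=B(x,r)$ is contained in $B(p_nx,3r_n)$. Therefore (6.3)–(6.5) give, with $\phi=\phi_{n,p_nx}$,
$$
\begin{aligned}
\inf_{c\in\mathbb R}\int_B(u-c)^2d\nu&\le C\Psi(x,r)\,\Gamma(u;CB),\\
\int u^2d\Gamma(\phi)&\le C\,\Gamma(u;CB)+\frac C{\Psi(x,r)}\int_{CB}u^2d\nu .
\end{aligned}\tag{6.6}
$$
Both inequalities extend from $\mathcal C$ to $\mathcal F$ by density. For the second, use quasi-continuous versions and Fatou's lemma.

### Proofs of the main results

**Theorem 1.** Let $\beta>2\theta(X)$ and use Case I. Then $X$ is connected, $m$ is doubling, and $\Psi(x,r)\asymp r^\beta$. So (6.6) and (F1) give $\mathrm{HKE}(\beta)$. Nonexistence for $\beta<2\theta(X)$ is (F2). ∎

**Corollary 2.** If $X$ is doubling and quasiconvex, then $\theta(X)=1$, and Theorem 1 and (F3) apply. Conversely, a space with a doubling measure is doubling, and (F3) gives quasiconvexity. ∎

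**Corollary 3.** Sufficiency follows from Theorem 1 and (F2). For necessity, (F4) and (F2) show that $X$ is linearly connected in a quasisymmetrically equivalent metric. Linear connectedness is preserved by quasisymmetries. ∎

**Theorem 4.** Use Case II. We turn $\Psi$ into a metric, as in [BM]. By (6.1) there are $0<\beta_1\le\beta_2$ such that
$$
C^{-1}(R/r)^{\beta_1}\le\Psi(x,R)/\Psi(x,r)\le C(R/r)^{\beta_2}\qquad(0<r\le R). \tag{6.7}
$$
Also $\Psi(x,r)\asymp\Psi(y,r)$ when $d(x,y)\le r$. Hence
$$q(x,y)=\Psi(x,d(x,y))+\Psi(y,d(x,y)),\qquad q(x,x)=0,$$
is a quasimetric. By [He, Proposition 14.5] there are $\beta'>2$ and a metric $d'$ with $d'(x,y)^{\beta'}\asymp\Psi(x,d(x,y))$.

By (6.7), $d'$ is quasisymmetric to $d$ and is complete. For each $x$ and $t>0$ there is $r$ with $\Psi(x,r)\asymp t^{\beta'}$. Any fixed dilate of either of the balls $B_d(x,r)$ and $B_{d'}(x,t)$ is then contained in a fixed dilate of the other. Thus $\mu$ is doubling for $d'$, and (6.6) becomes the hypothesis of (F1) in the metric $d'$, with exponent $\beta'$. ∎
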